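\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\sH}{\mathsf H}
\newcommand{\g}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}_2^+(\R)}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{From scale to conformal covariance in $1+2$ dimensions:\\
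An entropic Bisognano--Wichmann Theorem for double cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Theorems deriving conformal invariance from scale invariance are known in two and in four spacetime dimensions. We prove one in dimension three. Consider a dilation covariant net of hyperfinite factors on $\R^{1,2}$ with the Bisognano--Wichmann property, additivity and Haag duality. Assume that the vacuum conditional mutual information of separated regions is finite and continuously differentiable in their shape. Then the modular groups of the double cones generate a positive energy representation of the conformal group, and the net is covariant under it. No stress tensor, pointlike field or condition on scaling dimensions is used. The main step is the construction of a canonical renormalized entanglement entropy, whose scale invariance forces strong subadditivity to be saturated on light cones.
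\end{abstract}

\section{Introduction}

In Algebraic Quantum Field Theory, spacetime symmetries can often be recovered from the modular groups of local algebras. The Bisognano--Wichmann property identifies the modular group of a wedge with the flow of an Euler element of the Poincar\'e algebra. In a conformal theory the same holds for double cones, with Euler elements of the conformal algebra (\cite{BGL93,MNO26}). Morinelli, Neeb and \'Olafsson propose in \cite[\S6]{MNO26} to use this structure for an old problem: \emph{does dilation covariance imply conformal covariance?} They formulate it in dimension $1+3$. What is known depends strongly on the dimension.
\begin{itemize}
\item In dimension $1+1$ there is the argument of Zamolodchikov and Polchinski \cite{Po88}, and an operator algebraic theorem of Morinelli and Tanimoto \cite{MT19}.
\item In dimension $1+3$ the recent preprint \cite{OAI26} derives local conformal Ward identities for theories with a stress tensor, a local dilation current and a discrete spectrum of dimensions; see also \cite{Na26}. It leaves the global action on the net open.
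\item In dimension $1+2$, the dimension of the usual critical phenomena, there are perturbative arguments (see \cite{Na15}), but we know of no general theorem. Some hypothesis is needed, since the free Maxwell field is a counterexample (\cite{ENR11}).
\end{itemize}

We treat the dimension $1+2$. Our hypothesis concerns the conditional mutual information, formally
\[ I(A:C|B)=S(AB)+S(BC)-S(B)-S(ABC), \]
where $S$ is the entanglement entropy of the vacuum. Each term is infinite, but the combination has an intrinsic meaning in $[0,\infty]$. The divergences of $S$ are expected to be local along the boundary, so that they cancel when $A$ and $C$ do not touch (\cite{CH22,VR25}). We assume that $I(A:C|B)$ is then finite and continuously differentiable in the shape of the regions. Our main result, Theorem~\ref{thm:main}, states that \emph{under this assumption, every additive, Haag dual, dilation covariant net of hyperfinite factors with the Bisognano--Wichmann property is conformally covariant.} The conclusion is global: it provides a unitary representation acting on the bounded net. The entropic assumption remains a hypothesis, and we do not verify it in a model.

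The proof starts from the idea behind the $F$-theorem of Casini and Huerta \cite{CH12}, which is to apply strong subadditivity to cuts of a light cone. That argument works with a regularized entropy and controls its errors by a conformal ultraviolet fixed point, which we cannot presuppose. Moreover, a regularized entropy need not be scale invariant in a scale invariant theory. For the Maxwell field it contains a logarithm of the radius.

We therefore construct a canonical finite entropy on cell decompositions. Haag duality fixes its normalization and excludes the logarithm. Its scale invariance becomes a sum rule, and strong subadditivity becomes a comparison principle. Together they show that the vacuum is a Markov state on every light cone (Theorem~\ref{thm:markov}). We then compare future and past cones by an Abel transform. It follows that the modular Hamiltonian of a double cone depends linearly on its Euler element.

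Several ingredients have predecessors. Finite entropy functions were obtained from mutual information in \cite{CH04,LX18} for intervals. The cancellation of boundary terms that we use is that of \cite{KP06,LW06}. Our definition of $I(A:C|B)$ follows the approximation method of \cite{Sh15}, and its relation to Haag duality is close to \cite{LvL26}. Casini, Test\'e and Torroba \cite{CTT17} found the Markov property on null planes, and on light cones for theories already known to be conformal. We use their idea of applying half-sided modular inclusions to null cuts.

The paper is organized as follows.
\begin{itemize}
\item Section~\ref{sec:2} introduces the setting and states the main theorem.
\item Section~\ref{sec:3} constructs the entropy and proves the Markov property.
\item Section~\ref{sec:4} constructs the representation of the conformal group.
\item Section~\ref{sec:5} lists open problems, and the appendix collects facts on standard subspaces.
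\end{itemize}

\noindent\textbf{Notation and conventions:}
\begin{itemize}
\item On $\R^{1,2}$ we write $x^2=x_0^2-\mathbf x^2$ and $e_0=(1,0,0)$. The open forward cone is $V_+$, and $O(a,b)=(a+V_+)\cap(b-V_+)$ is a double cone. The relation $O_1\Subset O$ means $\overline{O_1}\subset O$.
\item $\cP$ is the connected Poincar\'e group and $\fp$ its Lie algebra. $G$ is the simply connected group of the conformal algebra $\g=\mathfrak{so}_{2,3}(\R)$.
\item For a double cone, wedge or light cone $O$, we write $h_O\in\g$ for the Euler element whose flow preserves $O$ and is future directed on $O$.
\item $\hat a\in\R^{2,3}$ is the usual null lift of $a\in\R^{1,2}$. Its coordinates span the functions $1,a_\mu,a^2$, and $\langle\hat a,\hat b\rangle=-\frac12(a-b)^2$. We identify $\g$ with $\Lambda^2\R^{2,3}$ so that $h_{O(a,b)}=\hat a\wedge\hat b/\langle\hat a,\hat b\rangle$. These elements span $\g$ as $(a,b)$ runs through any open set.
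\end{itemize}

\section{Preliminaries}\label{sec:2}

\subsection{Regions and nets}

Let $D$ be a compact rectangle or cylinder, with a finite triangulation by straight triangles. A \emph{sheet} is a continuous map $F\colon D\to\R^{1,2}$, smooth on each closed triangle, such that
\begin{equation}\label{eq:sheet}
-(F(p)-F(q))^2\ge c\,\mathrm{dist}(p,q)^2\qquad(p,q\in D)
\end{equation}
for some $c>0$. Sheets form an open subset of the Fr\'echet space of such piecewise smooth maps. The set $F(D)$ is the graph of a function with Lipschitz constant $<1$, so it lies in a Cauchy surface $\Sigma$ of the same kind.

The \emph{faces} are the images of the triangles and the closures of the components of $\Sigma\setminus F(D)$. A \emph{region} is a union of faces. Boolean operations on regions refer to their sets of faces, and $XY$ denotes the union of regions without a common face. Regions are \emph{separated} if they are disjoint as closed sets. The open domain of dependence $O(X)$ of a region consists of the points that are spacelike to $\partial X$ and whose spatial projection lies in that of $X$. In particular, it does not change if $\Sigma$ is deformed away from $\partial X$.

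\begin{defn}\label{def:net}
Let $O\mapsto\cA(O)$ assign von Neumann algebras on a separable Hilbert space $\cH$ to the open subsets of $\R^{1,2}$, with $\cA(\emptyset)=\mathbb C$. Put $\cA(X):=\cA(O(X))$. We consider the following properties:
\begin{itemize}
\item[(A1)] \textbf{Isotony and locality:} $\cA$ is isotone and local, and $\cA(\bigcup_nO_n)=\bigvee_n\cA(O_n)$ for increasing sequences.
\item[(A2)] \textbf{Scale covariance:} $\cA$ is covariant under a continuous unitary positive energy representation $U$ of the dilation--Poincar\'e group $\cP\rtimes\R_+$.
\item[(A3)] \textbf{Vacuum:} There is a $U$-invariant unit vector $\Omega$, cyclic for every $\cA(O)$ with $O\ne\emptyset$.
\item[(A4)] \textbf{Bisognano--Wichmann property:} $U(\exp th_W)=\Delta_W^{-it/2\pi}$ for every wedge $W$, where $\Delta_O$ denotes the modular operator of $(\cA(O),\Omega)$.
\item[(A5)] \textbf{Additivity and Haag duality:} For all regions $X,Y$ of a sheet, $\cA(X)$ is a hyperfinite factor, $\cA(X\cup Y)=\cA(X)\vee\cA(Y)$, and $\cA(X^c)=\cA(X)'$.
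\end{itemize}
\end{defn}

\subsection{Conditional mutual information}

Let $\omega=\langle\Omega,\cdot\,\Omega\rangle$. In this subsection all algebras are hyperfinite factors on $\cH$, and a \emph{matrix algebra} is a finite-dimensional one. We write $\cN_n\nearrow\cN$ if $\cN_n\subset\cN$ and every element of $\cN$ is the strong$^*$ limit of a bounded sequence $x_n\in\cN_n$. For an inclusion $\cN\subset\cM$ there are matrix algebras $N_n\subset M_n$ with $N_n\nearrow\cN$ and $M_n\nearrow\cM$, because $\cM=N_n\otimes(N_n'\cap\cM)$.

For a matrix algebra $C\subset\cN'$, let $I(\cN:C)$ be Araki's relative entropy of $\omega|_{\cN\otimes C}$ with respect to the product of its marginals. We use the following known facts.
\begin{itemize}
\item $I(\cN_n:C)\to I(\cN:C)$ if $\cN_n\nearrow\cN$, by Kosaki's formula \cite[Ch.~5]{OP93}. Hence strong subadditivity and its consequences pass to this setting from finite dimensions. So does the norm continuity of $I(\cN:C)$ in the state (\cite{AF04}).
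\item With the von Neumann entropy $S_{\rm vN}$, we have
\begin{equation}\label{eq:dual}
I(\cN:C)+I((\cN\vee C)':C)=2S_{\rm vN}(\omega|_C).
\end{equation}
This is the identity $S_\cM(\omega\|\omega\circ E)+S_{\cN'}(\omega\|\omega\circ E')=\log[\cM:\cN]$ of \cite[Cor.~1]{Ho20} for the minimal expectations $E,E'$, applied to $\cM=\cN\vee C$. It shows that $I(\cdot:C)$ is also continuous along decreasing sequences.
\end{itemize}
For $\cN\subset\cM$ and $\cE\subset\cM'$ we define
\[ I(\cN\subset\cM:\cE):=\sup_{C\subset\cE}\big(I(\cM:C)-I(\cN:C)\big)\in[0,\infty], \]
where $C$ runs through matrix algebras. This quantity is increasing in $\cE$. For regions without common faces we put
\[ I(A:C|B):=I\big(\cA(B)\subset\cA(AB):\cA(C)\big). \]

\begin{lem}\label{lem:cmi}
{\rm(a)} The supremum equals the limit along any sequence of matrix algebras $C_n\nearrow\cE$. In particular, it is additive along chains $\cN_1\subset\cN_2\subset\cN_3$.

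{\rm(b)} Assume {\rm(A5)}. Then $I(A:C|B)$ is symmetric in $A$ and $C$, and
\begin{align}
I(A_1A_2:C|B)&=I(A_1:C|B)+I(A_2:C|BA_1),\label{eq:chain}\\
I(A:C|B)&=I(A:C|(ABC)^c).\label{eq:pure}
\end{align}
\end{lem}

\begin{proof}
(a) Fix $C\subset\cE$. Approximating its matrix units, we obtain unital completely positive maps $\Phi_n\colon C\to C_n$ converging pointwise strongly to the inclusion. The states $x\otimes c\mapsto\omega(x\Phi_n(c))$ on $\cM\otimes C$ converge to $\omega$ in norm. By data processing, the difference $I(\cM:C)-I(\cN:C)$ in these states is at most $I(\cM:C_n)-I(\cN:C_n)$. Continuity in the state gives the claim.

(b) Take increasing sequences of matrix algebras $A_n$ and $C_m$ generating $\cA(A)$ and $\cA(C)$. The expression
\begin{align*}
i_{nm}(\cN)&:=I(\cN\vee A_n:C_m)-I(\cN:C_m)\\
&\phantom{:}=I(\cN:A_n\vee C_m)-I(\cN:A_n)-I(\cN:C_m)+I(A_n:C_m)
\end{align*}
is symmetric in $A_n,C_m$ and increasing in $n,m$. By additivity, $I(A:C|B)=\sup_{n,m}i_{nm}(\cA(B))$. This gives the symmetry, and \eqref{eq:chain} follows from (a). The algebras $\cN_n=(\cA(B)\vee A_n\vee C_n)'$ decrease to $\cA((ABC)^c)$. For $n\ge k$, \eqref{eq:dual} yields
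\[ i_{nn}(\cA(B))=i_{nn}(\cN_n)\ge i_{kk}(\cN_n). \]
Letting $n\to\infty$ and then $k\to\infty$ gives ``$\ge$'' in \eqref{eq:pure}. Now exchange $B$ and $(ABC)^c$.
\end{proof}

The next lemma is a version of Petz's equality condition that requires no relative commutants. The resolvent estimate in its proof is taken from \cite{CV20}.

\begin{lem}\label{lem:petz}
Let $\cN\subset\cM$ and $\cE_0\subset\cE_1\subset\cM'$. Let $\Omega$ be cyclic for $\cN\vee\cE_0$ and separating for $\cM\vee\cE_1$. If $I(\cN\subset\cM:\cE_0)=I(\cN\subset\cM:\cE_1)<\infty$, then
\[ \Delta_{\cM\vee\cE_1}^{it}\Delta_{\cM\vee\cE_0}^{-it}=\Delta_{\cN\vee\cE_1}^{it}\Delta_{\cN\vee\cE_0}^{-it}\qquad(t\in\R). \]
\end{lem}

\begin{proof}
Approximate $\cE_0\subset\cE_1$ by matrix algebras $E_n\subset E_n\otimes C$. Then approximate $\cN\subset\cM$ sufficiently well by $N_n\subset N_n\otimes A$, and put $B=N_n\vee E_n$. We suppress the index $n$ on $A,B,C$. The algebras $B,AB,BC,ABC$ approximate the four algebras of the statement, and $I(A:C|B)\to0$ by Lemma~\ref{lem:cmi}(a).

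Let $\rho$ denote the density matrices of $\omega$. Consider the relative modular operator
\[ \nabla_1x\Omega=\rho_{AB}\rho_C\,x\,\rho_{ABC}^{-1}\Omega\qquad(x\in ABC). \]
Its compression to $BC\Omega$ is $\nabla_0x\Omega=\rho_B\rho_C\,x\,\rho_{BC}^{-1}\Omega$. With $\xi_s=(\nabla_1+s)^{-1}\Omega-(\nabla_0+s)^{-1}\Omega$, we therefore have
\begin{align*}
I(A:C|B)&=\int_0^\infty\langle\Omega,\xi_s\rangle\,ds=\int_0^\infty\langle\xi_s,(\nabla_1+s)\xi_s\rangle\,ds\\
&\ge\int_0^\infty s\|\xi_s\|^2ds=\frac\pi2\int_\R\frac{\|\nabla_1^{it}\Omega-\nabla_0^{it}\Omega\|^2}{\sinh^2\pi t}\,dt.
\end{align*}
The last step is the Plancherel formula for the Mellin transform. So along a subsequence, and for almost every $t$, the unitaries $w_n=\rho_{ABC}^{it}\rho_{AB}^{-it}\rho_B^{it}\rho_{BC}^{-it}$ satisfy $w_n\Omega\to\Omega$. As $\Omega$ is separating, $w_n\to1$ in the strong$^*$ topology. For $x\in B$,
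\[ \Delta_{ABC}^{it}\Delta_{AB}^{-it}\Delta_B^{it}x\Omega=w_n\,\rho_{BC}^{it}\,x\,\rho_{BC}^{-it}\,w_n^*\Omega. \]
Insert a bounded sequence $x_n$ converging to a given element of $\cN\vee\cE_0$ and use (H2) from the appendix. This proves the assertion for almost all $t$, hence for all $t$.
\end{proof}

\subsection{The main theorem}

Our last hypothesis is the following.
\begin{itemize}
\item[(Ent)] \textbf{Finite conditional entanglement:} If $A$ and $C$ are separated, then $I(A:C|B)$ is finite and is a $C^1$-function of the sheet $F$.
\end{itemize}
Here the triangulation and the sets of faces are kept fixed. As usual in Fr\'echet spaces, $C^1$ means that the directional derivatives exist and are jointly continuous. No bound or growth condition is imposed.

\begin{thm}\label{thm:main} {\rm(Conformal Covariance Theorem)}
Let $\cA$ be a net on $\R^{1,2}$ satisfying {\rm(A1)--(A5)} and {\rm(Ent)}. Then there is a unitary positive energy representation $\tilde U$ of $G$ that fixes $\Omega$, extends $U|_\cP$, and has the following properties.
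\begin{itemize}
\item[\rm(a)] $\tilde U(g)\cA(O)\tilde U(g)^*=\cA(gO)$ for every double cone $O$ and every $g\in G$ that is joined to the identity by a path $g_s$ with $g_s\overline O\subset\R^{1,2}$.
\item[\rm(b)] $\tilde U(\exp th_O)=\Delta_O^{-it/2\pi}$ for all double cones, wedges and light cones $O$.
\end{itemize}
\end{thm}

By (a), the dilations in $U$ and in $\tilde U$ differ by an internal symmetry. Moreover, the net extends to the Einstein universe $\R\times\mathbb S^2$ by \cite{BGL93}.

\begin{rem}
The two familiar non-conformal examples are excluded for different reasons. The Maxwell net is generated by the gradient of a free massless scalar field and violates Haag duality. The second quantization of the direct integral of the scalar one-particle nets over all masses $m>0$ has an irreducible light cone algebra. Its continuum of independent fields makes the mutual information of separated discs infinite.
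\end{rem}

From now on we assume the hypotheses of Theorem~\ref{thm:main}.

\section{Renormalized entropy and the Markov property}\label{sec:3}

\subsection{A canonical entropy}

Partition the faces of a sheet into regions, called \emph{cells}. Two cells are \emph{adjacent} if they are not separated. We call the partition \emph{simple} if its adjacency graph has no clique of size $4$ and no induced $4$-cycle.

\begin{prop}\label{prop:S}
For a simple partition there is a unique real function $S$ on the unions of cells such that
\begin{itemize}
\item[\rm(S1)] $S(\emptyset)=0$ and $S(Y^c)=S(Y)$,
\item[\rm(S2)] $S(ab)=S(a)+S(b)$ for adjacent cells $a,b$,
\item[\rm(S3)] $S(AB)+S(BC)-S(B)-S(ABC)=I(A:C|B)$ if $A$ and $C$ are separated.
\end{itemize}
Let $Z$ be a possibly empty union of cells that is separated from $Y$ or from $Y^c$. Then $S(Y)$ is a linear combination of numbers $I(A:C|B)$, where $A,C$ are separated and none of $A,B,C$ splits $Z$. The coefficients depend only on $Y$ and on the graph in which $Z$ is contracted to one vertex.
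\end{prop}

We refer to the last two sentences as the \emph{locality} of $S$.

\begin{proof}
Let $Q$ be a set of cells. If $Q$ is a clique, put $J(Q)=0$. Otherwise choose non-adjacent cells $a,c\in Q$ and put
\[ J(Q)=-\sum_{B\subset Q\setminus\{a,c\}}(-1)^{|Q|-|B|}I(a:c|B). \]
The pairs $(a,c)$ and $(a,c')$ give the same value, as one sees by expanding $I(a:cc'|B)$ in two ways with \eqref{eq:chain}. Two disjoint non-adjacent pairs are linked by a third one, since there is no induced $4$-cycle. So $J$ is well defined. By M\"obius inversion, $S_0(Y)=\sum_{Q\subset Y}J(Q)$ satisfies (S3) for single cells $A,C$, and then in general by \eqref{eq:chain}.

By \eqref{eq:pure}, the function $\frac12(S_0(Y)+S_0(Y^c))$ also satisfies (S3). Subtracting a constant gives (S1). For an edge $e$, let $P_e(Y)$ be $1$ if $Y$ contains exactly one end of $e$, and $0$ otherwise. Adding multiples of the $P_e$ preserves (S1) and (S3). It allows us to arrange (S2), because $P_e(a)+P_e(b)-P_e(ab)=2\delta_{e,\{a,b\}}$.

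For the remaining assertions we may assume that $Z$ is separated from $Y$. Let $T$ be a function on the subsets of the contracted graph that satisfies (S1), and (S2) for edges not containing $Z$. Suppose that the left hand sides of (S3) vanish for $T$. Expand
\[ T(X)=\sum_{Q\neq\emptyset}t_Q\big((-1)^{|Q\cap X|}-1\big). \]
Only cliques occur, by the vanishing in (S3), and only sets of even size, by (S1). A clique meeting $Y$ does not contain $Z$, so if it occurs, it is an edge. Its coefficient vanishes by (S2). Hence $T(Y)=0$. So, on the functions satisfying these instances of (S1) and (S2), the functional $T\mapsto T(Y)$ is a linear combination of the left hand sides of (S3). This proves locality, and uniqueness is the case $Z=\emptyset$.
\end{proof}

\subsection{Cuts of the light cone}

We identify $\R^{1,2}$ with the real symmetric $2\times2$ matrices, so that $x^2=\det x$. The group $\GL$ acts by $x\mapsto gxg^\top$ through Lorentz transformations and dilations. The points of $\partial V_+$ are the matrices $zz^\top$ with $z\in\R^2$. We write $[z,w]=\det(z,w)$, so that $2\,zz^\top\cdot ww^\top=[z,w]^2$.

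A function $\tau\in C(\R/\pi\Z)$ defines the centrally symmetric star body $L_\tau\subset\R^2$ with radial function $e^\tau$. It also defines the \emph{cut} $\{zz^\top:z\in\partial L_\tau\}$ of the light cone and the open set
\[ O_\tau=\{x\in V_+: x^{1/2}\mathbb D\subset L_\tau^\circ\}, \]
where $\mathbb D$ is the closed unit disc. This set increases with $\tau$. It consists of the points of $V_+$ whose causal past misses the cut, and it is the domain of dependence of any spacelike disc bounded by the cut. Ellipses centered at $0$ correspond to the double cones $O(0,b)$.

Put $\Delta_\tau=\Delta_{O_\tau}$. If $\|\tau'-\tau\|_\infty\le\eps$, then $O_{\tau'}$ lies between the dilates $O_{\tau\pm\eps}$ of $O_\tau$. So $\Delta_\tau^{it}$ depends strongly continuously on $\tau$, by (H2).

A \emph{marked cut} is a parametrization
\[ z(s)=e^{\tau(\theta(s))}(\cos\theta(s),\sin\theta(s)),\qquad\theta(s+N)=\theta(s)+\pi, \]
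with an integer $N\ge20$, that is continuous, and smooth with $\theta'>0$ on each interval $[j,j+1]$, $j\in\Z$. We call the marking $\theta$ \emph{$\delta$-fine} if $\theta'\le\delta$ and $\log\theta'$ oscillates by at most $\delta$ on every interval of length $1$. With $\dot z(s):=z(s+1)-z(s)$, we define the ribbon
\begin{equation}\label{eq:ribbon}
F_z(s,y)=(1+y)\,z(s)z(s)^\top-y\,\dot z(s)\dot z(s)^\top,\qquad s\in\R/N\Z,\quad|y|\le\tfrac12.
\end{equation}
We call $z$ \emph{admissible} if $F_z$ is a sheet.

\begin{lem}\label{lem:adm}
For every $\Lambda$ there is a $\delta>0$ such that every $\delta$-fine marking of a $\Lambda$-Lipschitz function $\tau$ is admissible.
\end{lem}

\begin{proof}
After a dilation, $|\tau|\le\pi\Lambda$. Let $w=\max(\theta'(s),\theta'(\tilde s))$, and let $\delta\le1/R$ for an integer $R$. If $s,\tilde s$ have distance at least $R$ in $\R/N\Z$, then $|[z(s),z(\tilde s)]|\ge cRw$, whereas $\dot z=O(w)$ at both points. Hence
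\[ -(F_z(s,y)-F_z(\tilde s,\tilde y))^2\ge\tfrac14[z(s),z(\tilde s)]^2-Cw^2>0 \]
if $R=R(\Lambda)$ is large.

For closer pairs, we rotate and dilate so that $z(s)=(1,0)$, apply $\mathrm{diag}(1,1/\theta'(s))$, and shift $s$ to $0$. As $\delta\to0$, the resulting curves converge to the line $s\mapsto(1,s)$ in the Lipschitz norm on $[-R-1,R+1]$, uniformly in $z$. For this line, the left hand side of \eqref{eq:sheet} equals $(1+y)(1+\tilde y)(s-\tilde s)^2+(y-\tilde y)^2$. The inequality \eqref{eq:sheet} is stable under perturbations that are small in the Lipschitz norm.
\end{proof}

Let $z$ be admissible. We divide the ribbon into ten rows of height $\frac1{10}$. We cut each row into $N$ bricks of length $1$, at the integers and at the half-integers in alternate rows. The bricks and the two complementary faces form a simple partition. Since $\det F_z=-y(1+y)[z,\dot z]^2$, the five rows with $y\le0$ and the bounded complementary face form a region $X$ with $O(X)=O_\tau$. We put
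\[ S(z):=S(X). \]
By Proposition~\ref{prop:S} and (Ent), this is a $C^1$-function of $z$. The construction is canonical, and $F_{gz}=gF_zg^\top$. So $S$ is invariant under integer shifts of $s$, and
\begin{equation}\label{eq:inv}
S(gz)=S(z)\qquad(g\in\GL).
\end{equation}

\begin{lem}\label{lem:local}
Let $z_t=e^{tb}z$, $0\le t\le t_0$, be admissible marked cuts with functions $\tau_t$. Suppose that $b\ge0$ is supported, modulo $N$, in an integer interval $[i,j]$ with $j-i\le N-15$. If $t\le t'$ are sufficiently close, then
\[ S(z_{t'})-S(z_t)=\ell-I(\cN\subset\cM:\cE). \]
Here $\ell\in\R$ and $\cN\subset\cM$ depend only on the restrictions of $z_t$ and $z_{t'}$ to $[i-6,j+6]$, and
\[ \cE=\cN'\cap\cA(O_{\tau_t}),\qquad\cA(O_{\tau_t})=\cN\vee\cE,\qquad\cA(O_{\tau_{t'}})=\cM\vee\cE. \]
\end{lem}

\begin{proof}
Let $F=F_{z_t}$ and $F^+=F+\vartheta(y)(F_{z_{t'}}-F)$. Here $\vartheta$ is a fixed smooth function that is $1$ for $|y|\le\frac1{10}$ and $0$ for $|y|\ge\frac2{10}$. We can pass from $F^+$ to $F_{z_{t'}}$ by changing the map first for $y\ge\frac1{10}$ and then for $y\le-\frac1{10}$. For $t'$ close to $t$, all these maps are sheets. By locality, neither change affects $S(X)$.

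Let $Z_0$ consist of the bricks in the four middle rows that meet $i-1\le s\le j$. Let $Z_k$ consist of the cells at graph distance at most $k$ from $Z_0$. Put
\[ Y_0=X\cap Z_1,\qquad Y=X\cap Z_2,\qquad E=X\setminus Y. \]
For both $F$ and $F^+$, property (S3) gives
\begin{equation}\label{eq:split}
S(X)=S(X\setminus Y_0)-S(Y\setminus Y_0)+S(Y)-I(Y_0:E|Y\setminus Y_0).
\end{equation}
The two sheets agree outside $Z_0$. By locality with $Z=Z_0$, the first two terms on the right are the same for both. By locality with $Z=Z_3^c$, the term $S(Y)$ depends only on the sheet over $[i-6,j+5]$. Let $\ell$ be its increment.

Let $\cE=\cA(E)$, and let $\cN$ and $\cM$ be the algebras of $Y$ for $F$ and $F^+$. By (A5), $\cA(Y)=\cA(X)\cap\cE'$ in both cases. So $\cN\subset\cM$ by isotony, and the other relations also follow from (A5). By Lemma~\ref{lem:cmi}(a), the conditional mutual information in \eqref{eq:split} increases by $I(\cN\subset\cM:\cE)$.
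\end{proof}

Let $\chi_j$ be the $N$-periodic tent function with $\chi_j(j)=1$ and support $[j-1,j+1]+N\Z$. Put
\[ \alpha_j(z):=\frac d{dt}\Big|_{t=0}S(e^{t\chi_j}z). \]
This is a continuous $\GL$-invariant function of $z$.

\begin{prop}\label{prop:alpha}
For admissible marked cuts the following assertions hold.
\begin{itemize}
\item[\rm(a)] {\rm(Sum rule)} $\sum_{j\in\Z/N\Z}\alpha_j(z)=0$.
\item[\rm(b)] {\rm(Comparison)} If $z=z^*$ on $[j-7,j+7]$ and $L_\tau\subset L_{\tau^*}$, then $\alpha_j(z)\ge\alpha_j(z^*)$. The periods may differ.
\item[\rm(c)] $\alpha_j(z)=0$ for the ellipses $z(s)=g(\cos\frac{\pi s}N,\sin\frac{\pi s}N)$, $g\in\GL$.
\item[\rm(d)] There is a constant $C$ such that $\alpha_0(z)\ge-C$ whenever $z|_{[-7,7]}$ is sufficiently close to $(1,s)$ in the piecewise smooth topology.
\end{itemize}
\end{prop}

\begin{proof}
Since $\sum_j\chi_j=1$, (a) is the invariance \eqref{eq:inv} under dilations. Assertion (b) follows from Lemma~\ref{lem:local} and monotonicity in $\cE$. In (c) all $\alpha_j$ coincide by rotation invariance, so (a) applies. For (d), replace $E$ in the proof of Lemma~\ref{lem:local} by the larger region $Z_2^c$. Then $\alpha_0(z)$ is bounded below by a directional derivative of $S(Y)-I(Y_0:Z_2^c|Y\setminus Y_0)$. This is a $C^1$-function of the rectangular sheet over $[-7,6]$.
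\end{proof}

\subsection{Saturation of strong subadditivity}

We call a sequence $z_n$ of markings of a fixed cut \emph{uniform} if the following hold uniformly in $s$. On each interval $[j,j+1]$ we have $z_n''=-\nu^2z_n$ with a constant $\nu=o(1)$, and $[z_n,z_n']=w_n(1+o(1))$ for numbers $w_n\to0$.

Since $\theta'=e^{-2\tau}[z,z']$, such markings are admissible for large $n$. At an integer, the one-sided derivatives satisfy $z'_+=az+cz'_-$, where
\[ c=\frac{[z,z'_+]}{[z,z'_-]}\to1,\qquad a=\frac{[z'_+,z'_-]}{[z,z'_-]}=O(w_n). \]
We \emph{normalize} $z_n$ at an index $j_n$ by shifting $j_n$ to $0$ and using $\GL$ to arrange $z_n(0)=(1,0)$ and $z_n'(0+)=(0,1)$. The normalized curves then converge to $(1,s)$ on every bounded interval, in the piecewise smooth topology.

Consider the marked rectangle $p_m$ with $N=4m$, given by $p_m(s)=(1,s)$ on $[-m,m]$ and by $p_m(s)=(2-s/m,m)$ on $[m,3m]$. Up to $\GL$, this is a uniform sequence of markings of a square. We only consider $m$ so large that it is admissible.

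\begin{lem}\label{lem:flat}
We have $a:=\inf_m\alpha_0(p_m)\le0$.
\end{lem}

\begin{proof}
For $|j|\le m-7$, the normalization of $p_m$ at $j$ agrees with $p_{2m}$ on $[-7,7]$ and lies inside it. So $\alpha_j(p_m)\ge a$ by comparison. By the symmetry of the square, the same holds on the other side. For the at most $28$ remaining indices, Proposition~\ref{prop:alpha}(d) gives $\alpha_j(p_m)\ge-C$ when $m$ is large. If $a>0$, this contradicts the sum rule as $m\to\infty$.
\end{proof}

We call $\tau$ \emph{elliptic} if $L_\tau$ is a finite union of centered ellipses. In this case we divide $\partial L_\tau/\pm$ into finitely many arcs $g(\cos\phi,\sin\phi)$, $0\le\phi\le\phi_0$, where $g\in\GL$ and $g\mathbb D\subset L_\tau$. For each arc we choose integers $N_n$ with
\[ N_n/n\to\det g,\qquad\mathrm{dist}(N_n\phi_0/\pi,\Z)\to0. \]
This is possible because the return times of a circle rotation to a neighborhood of $0$ have bounded gaps. We mark the arc by $\phi=\pi s/N_n$. On the last unit interval we change the speed by a factor $1+o(1)$, so that the arc ends at an integer. Concatenating the arcs, we obtain a uniform sequence $z_n$ with $w_n=\pi/n$.

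\begin{prop}\label{prop:sat}
For this sequence, $\sum_j|\alpha_j(z_n)|\to0$.
\end{prop}

\begin{proof}
If $j$ has distance at least $8$ from the ends of the arcs, then $z_n$ agrees on $[j-7,j+7]$ with a marked ellipse contained in $L_\tau$. So $\alpha_j(z_n)\le0$ by Proposition~\ref{prop:alpha}(b),(c).

The number of remaining indices is bounded. Let $j_n$ be one of them, normalize $z_n$ at $j_n$, and fix $m$. Let $z_n^*$ be the curve with $N=4m$ that equals $z_n$ on $[-m,m]$ and is affine on $[m,3m]$. Then $z_n^*\to p_m$, so it is an admissible marked cut for large $n$.

The two ends of the affine piece lie on ellipses contained in the normalized body of $z_n$. These ellipses converge to the strip $|x_1|\le1$. For large $n$ both of them contain the midpoint of the piece, which tends to $(0,m)$. By convexity, $z_n^*$ lies inside $z_n$. Comparison gives
\[ \limsup_n\alpha_{j_n}(z_n)\le\lim_n\alpha_0(z_n^*)=\alpha_0(p_m). \]
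As $m$ is arbitrary, Lemma~\ref{lem:flat} shows that the sum of the positive parts of the $\alpha_j(z_n)$ tends to $0$. By the sum rule, so does the sum of the negative parts.
\end{proof}

\begin{thm}\label{thm:markov} {\rm(Light Cone Markov Theorem)}
For all $\tau,\tau'\in C(\R/\pi\Z)$ and $t\in\R$,
\begin{equation}\label{eq:markov}
\Delta_{\tau\vee\tau'}^{it}\Delta_\tau^{-it}=\Delta_{\tau'}^{it}\Delta_{\tau\wedge\tau'}^{-it}.
\end{equation}
The same holds for the cuts of every future or past light cone.
\end{thm}

\begin{proof}
\emph{Step 1: A monotone functional.} Let $\sigma_0$ be elliptic, and let $\eps_1,\eps_2$ be the functions of two ellipses. Suppose that the sets $\{\eps_i\ge\sigma_0\}$ lie in the interiors of disjoint closed arcs $J_i$. Enlarging the arcs, we may assume that $\sigma_0$ is smooth on the two gaps between them. Put
\[ e=(\eps_2-\sigma_0)_+,\qquad\tau_r=\sigma_0\vee(\eps_1-r)\quad(r\ge0). \]
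Both $\tau_r$ and $\tau_r+e$ are elliptic, and $\tau_r=\sigma_0$ for large $r$. Choose $\Lambda$ larger than the Lipschitz constants of $\sigma_0$ and $\eps_1$. Let $\cT$ be the convex set of piecewise smooth $\Lambda$-Lipschitz functions that equal $\sigma_0$ outside $J_1$. Take $\delta$ from Lemma~\ref{lem:adm} for the constant $\Lambda+\mathrm{Lip}(e)$, and so small that both gaps are longer than $30\delta$.

Fix a marking for $\sigma_0$ and $e$ over $J_2$ and six further unit intervals on each side. Call a marking \emph{adapted} if it is $\delta$-fine and extends the fixed one. We choose the fixed marking much finer than $\delta$. Then every sufficiently fine marking over $J_1$ extends to an adapted one. Indeed, within the gaps a speed $w$ can be decreased geometrically to any smaller value at the cost of an angle $O(w/\delta)$, and the speeds can then be adjusted to close up.

For $\sigma\in\cT$ we put
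\[ \Gamma(\sigma)=S(\sigma)-S(\sigma+e), \]
where both cuts carry the same adapted marking. Apply Lemma~\ref{lem:local} to a fine subdivision of the path $\sigma+ue$, $0\le u\le1$. It shows that $\Gamma(\sigma)$ does not depend on the choice of this marking.

For $\sigma\le\sigma'$ in $\cT$, we choose a common adapted marking. We apply the same lemma to a fine subdivision of the segment from $\sigma$ to $\sigma'$, and to its translate by $e$. This gives a finite sum
\begin{equation}\label{eq:gamma}
\Gamma(\sigma')-\Gamma(\sigma)=\sum\big(I(\cN\subset\cM:\cE_1)-I(\cN\subset\cM:\cE_0)\big),\qquad\cE_0\subset\cE_1.
\end{equation}
All terms are non-negative, so $\Gamma$ is increasing.

\emph{Step 2: $\Gamma(\tau_r)$ is constant.} Fix $r$. Let $z_n$ and $z_n^*$ be markings of $\tau_r$ and $\tau_r+e$ as in Proposition~\ref{prop:sat}. We include the ends of $J_1$ among the ends of the arcs, and make the same choices over $J_1$ for both. Let $b_n$ be the sum of the $\chi_j$ for which $[j-7,j+7]$ lies over $J_1$, regarded as a function of the angle. For large $n$ it equals $1$ on $\{\eps_1\ge\sigma_0\}$. For $u=|r'-r|$ small we then have
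\[ \tau_r-ub_n\le\tau_{r'}\le\tau_r+ub_n\qquad\text{in }\cT. \]
We compute $\Gamma(\tau_r\pm ub_n)$ with an adapted marking that agrees with $z_n$ over $J_1$. By Proposition~\ref{prop:alpha}(b), $\alpha_j$ does not depend on the marking outside $[j-7,j+7]$. The monotonicity of $\Gamma$ therefore gives
\[ \limsup_{r'\to r}\frac{|\Gamma(\tau_{r'})-\Gamma(\tau_r)|}{|r'-r|}
\le\frac d{du}\Big|_{u=0}\Gamma(\tau_r+ub_n)\le\sum_j|\alpha_j(z_n)|+\sum_j|\alpha_j(z_n^*)|. \]
The right hand side tends to $0$. So $r\mapsto\Gamma(\tau_r)$ has derivative $0$ everywhere.

For $\sigma=\sigma_0$ and $\sigma'=\sigma_0\vee\eps_1$, every term of \eqref{eq:gamma} thus vanishes. Applying Lemma~\ref{lem:petz} to each term, we obtain \eqref{eq:markov} for $\tau=\sigma_0\vee\eps_1$ and $\tau'=\sigma_0\vee\eps_2$.

\emph{Step 3: General cuts.} Write $\tau=\sigma+b$ and $\tau'=\sigma+b'$ with $\sigma=\tau\wedge\tau'$. By continuity we may assume that $b$ and $b'$ have disjoint supports. Using thin ellipses, we approximate $\sigma$ uniformly by an elliptic $\sigma_0$. Likewise we approximate $\tau$ by $\sigma_0\vee\eps_1\vee\dots\vee\eps_k$ and $\tau'$ by $\sigma_0\vee\eps'_1\vee\dots\vee\eps'_l$. Here $\{\eps_i\ge\sigma_0\}$ and $\{\eps_j'\ge\sigma_0\}$ can be confined to arbitrarily short arcs meeting the supports of $b$ and $b'$, respectively.

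Let $\Delta_{ij}$ belong to the maximum of $\sigma_0,\eps_1,\dots,\eps_i,\eps'_1,\dots,\eps_j'$. By Step~2, $\Delta_{i,j+1}^{it}\Delta_{ij}^{-it}$ does not depend on the index $i$. Multiplying over $j$ gives \eqref{eq:markov} for the approximants, and hence for $\tau,\tau'$.

The other future cones are translates of $V_+$. We have used neither (A4) nor the positivity of the energy. So the argument also applies to the net $O\mapsto\cA(-O)$, which covers the past cones.
\end{proof}

\section{Bisognano--Wichmann for double cones}\label{sec:4}

In this section we only use (A1)--(A4) and Theorem~\ref{thm:markov}. We write
\[ \sH(O)=\overline{\cA(O)_{\rm sa}\Omega},\qquad K_O=-\frac1{2\pi}\log\Delta_O,\qquad V_O(t)=e^{itK_O}. \]
Let $\cH^\infty$ be the space of smooth vectors for $\cP$. We denote by $\cD(O)$ the complex span of the spaces $\sH(O_1)\cap\cH^\infty$, where $O_1\Subset O$ is a double cone. It is dense in $\cH$ for $O\neq\emptyset$. Put $\cD=\cD(\R^{1,2})$.

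\subsection{Modular Hamiltonians on local vectors}

Fix a double cone $O_0$ and $\psi\in\cD(O_0)$. Let $O_0\subset O\subset W$, where $W$ is a wedge. By (H1), the operators $(1+e^{2\pi(x-K_O)})^{-1}$ increase with $O$, and $\|\Delta_O^{1/2}\psi\|$ does not depend on $O$. For $x\ge0$ it follows that
\begin{equation}\label{eq:tail}
\|1_{\{|K_O|\ge x\}}\psi\|^2\le2\|1_{\{K_W\ge x/2\}}\psi\|^2+C_\psi e^{-\pi x}.
\end{equation}
By (A4), $\psi$ is smooth for $K_W$. Hence it is smooth for $K_O$, with bounds that are uniform in $O$. Consequently $K_{O_n}\psi\to K_O\psi$ whenever $O_0\subset O_n\subset W$ and $\Delta_{O_n}^{it}\to\Delta_O^{it}$ strongly. The function
\[ f(O):=\langle\psi,K_O\psi\rangle \]
is increasing. Differentiating \eqref{eq:markov}, we obtain for cuts enclosing $O_0$ that
\begin{gather}
(K_{\tau\vee\tau'}+K_{\tau\wedge\tau'})\psi=(K_\tau+K_{\tau'})\psi,\label{eq:val}\\
\mathrm{Im}\big\langle(K_\tau-K_{\tau\wedge\tau'})\psi,(K_{\tau'}-K_{\tau\wedge\tau'})\psi\big\rangle=0.\label{eq:comm}
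\end{gather}
For \eqref{eq:comm}, note that $u_t=\Delta_{\tau\wedge\tau'}^{-it}\Delta_\tau^{it}$ and $u'_t=\Delta_{\tau\wedge\tau'}^{-it}\Delta_{\tau'}^{it}$ commute by \eqref{eq:markov}, and divide $\langle\psi,[u_t-1,u_t'-1]\psi\rangle=0$ by $t^2$.

Let $O_0\Subset a+V_+$. We parametrize $a+\partial V_+$ by $a+n/(2y)$, where $n=(1,\bn)$, $\bn\in\mathbb S^1$ and $y>0$. Cuts are now the graphs $y=\rho(\bn)$ of positive continuous functions. The double cone $O(a,b)$ corresponds to
\[ \rho=n\cdot\beta,\qquad\beta=\frac{b-a}{(b-a)^2}. \]
Let $y_0$ satisfy $O_0\subset O(a,a+e_0/y_0)$. By \eqref{eq:val}, $f$ is a monotone valuation on the lattice of the sets $\{y\ge\rho\}$, $0<\rho<y_0$. So it extends to a positive finitely additive function on the ring generated by their differences. Integrating continuous functions against it, we obtain a Radon measure $\mu=\mu_\psi$ on $\mathbb S^1\times(0,y_0)$. As $f$ is continuous in $\rho$, graphs are $\mu$-null, and
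\begin{equation}\label{eq:mu}
f(\rho)-f(\rho')=\mu\{\rho<y<\rho'\}\qquad(0<\rho\le\rho'<y_0).
\end{equation}

\begin{prop}\label{prop:axis}
Identify a timelike line with $\R$ by proper time. Let $a_0<b_0$ be points on it with $O_0\Subset O(a_0,b_0)$. For each $a<a_0$, the function $b\mapsto f(O(a,b))$ on $(b_0,\infty)$ is affine in $1/(b-a)$.
\end{prop}

\begin{proof}
We may assume that the line is the time axis. Let $E=\langle\psi,P_0\psi\rangle$, where $P_0$ is the energy, and put $q(a,b)=f(O(a,b))/(b-a)$.

\emph{Step 1: Parabolic cuts.} Fix $\bn$ and $s>b_0$. Put $u=x_0-\bn\cdot\mathbf x$ and $v=x_0+\bn\cdot\mathbf x$. For the point $c$ with coordinates $u_c,v_c\le a_0$ and vanishing transverse coordinate, let
\[ R(v_c,\kappa)=(c+V_+)\cap\{u<s\},\qquad\kappa=\frac1{s-u_c}. \]
Let $R(v_c,0)$ be the wedge $\{u<s,\ v>v_c\}$. The boosts of $R(v_0,0)$ act on the parameters $(v_c,\kappa)$ by dilations with center $(v_0,0)$. For $v_c\ge v_0$ and positive times they map $R(v_c,\kappa)$ into itself. By (A4) and (H3), $f$ is affine along the corresponding rays.

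By (A4), $f(R(v_c,0))$ is affine in $v_c$. So $\kappa^{-1}\big(f(R(v_c,0))-f(R(v_c,\kappa))\big)$ is constant along all these rays. Through each point there are rays of different slopes, so it is constant. Let $\Xi^+(s)$ be its average over $\bn$. The average of $f(R(a,0))$ is $\frac E2(s-a)$, since the boost generators and the spatial momenta cancel. Thus the average of $f((a+V_+)\cap\{u<s\})$ is
\[ \frac E2(s-a)-\frac{\Xi^+(s)}{s-a}. \]
Comparison with the wedges also shows that $f(O_0)\le f(O(a,b))\le\frac E2(b-a)$. So $q$ is bounded for $a<a_0$, $b>b_0$.

\emph{Step 2: Two Abel equations.} The set $(a+V_+)\cap\{u<s\}$ is the increasing union, as $\eps\downarrow0$, of the sets belonging to the cuts $\rho\vee\eps$. Here $\rho=\sin^2(\phi/2)/(s-a)$, and $\phi$ is the angle from $\bn$. By \eqref{eq:mu} and Fubini's Theorem, averaging $f$ over the rotations of $\rho$ is the same as averaging it over the constant cuts with values $\rho(\phi)$. The substitution $\rho(\phi)=1/(b-a)$ gives the absolutely convergent integral
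\begin{equation}\label{eq:abel+}
\frac1\pi\int_s^\infty\frac{q(a,b)}{\sqrt{b-s}}\,db=\frac E2(s-a)^{1/2}-\Xi^+(s)(s-a)^{-3/2}.
\end{equation}
The past cones give in the same way, for $s'<a_0$,
\begin{equation}\label{eq:abel-}
\frac1\pi\int_{-\infty}^{s'}\frac{q(a,b)}{\sqrt{s'-a}}\,da=\frac E2(b-s')^{1/2}-\Xi^-(s')(b-s')^{-3/2}.
\end{equation}
These formulas show that $\Xi^\pm$ are continuous.

\emph{Step 3: Compatibility.} Let $\varphi^+$ and $\varphi^-$ be test functions with integral $0$ on $(b_0,\infty)$ and $(-\infty,a_0)$. The functions
\[ \Phi^+(b)=\int_{s<b}\frac{\varphi^+(s)\,ds}{\sqrt{b-s}},\qquad\Phi^-(a)=\int_{s'>a}\frac{\varphi^-(s')\,ds'}{\sqrt{s'-a}} \]
decay with exponent $-3/2$. So $\iint q\,\Phi^-\Phi^+\,da\,db$ converges absolutely, and we can evaluate it by \eqref{eq:abel+} or by \eqref{eq:abel-}. With $\lambda=s-s'$, we have
\[ \int_0^\infty\frac{dx}{x^{1/2}(x+\lambda)^{3/2}}=\frac2\lambda,\qquad
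\int_0^L\Big(\frac{x+\lambda}x\Big)^{1/2}dx=L+\frac\lambda2\Big(1+\log\frac{4L}\lambda\Big)+o(1). \]
As $\varphi^\pm$ have integral $0$, only the term $-\frac\lambda2\log\lambda$ of the second integral contributes. So the terms containing $E$ agree in the two evaluations. What remains is
\[ \iint\varphi^+(s)\varphi^-(s')\,\frac{\Xi^+(s)-\Xi^-(s')}{s-s'}\,ds\,ds'=0. \]
Hence $\Xi^+(s)-\Xi^-(s')=(s-s')(p^+(s)+p^-(s'))$ for some functions $p^\pm$. Taking differences in both variables shows that $p^\pm$ are affine. So $\Xi^+$ is a polynomial of degree at most $2$.

For fixed $a$, the right hand side of \eqref{eq:abel+} is therefore a linear combination of $(s-a)^{1/2}$, $(s-a)^{-1/2}$ and $(s-a)^{-3/2}$. The mean of the left hand side over $[L,2L]$ is $O(\int_L^\infty|q|\,b^{-1/2}db)=o(1)$, so the first coefficient vanishes. The other two functions are multiples of the transforms of $(b-a)^{-1}$ and $(b-a)^{-2}$. In the variable $1/(b-a)$, \eqref{eq:abel+} is Abel's integral equation on a finite interval, whose integrable solution is unique.
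\end{proof}

\subsection{The conformal Lie algebra}

\begin{prop}\label{prop:lie}
There is a representation $\Pi$ of $\g$ by skew-symmetric operators on $\cD$ that extends $dU|_\fp$ and leaves $\cD(O)$ invariant for every double cone $O$. It satisfies $\Pi(h_O)=iK_O$ on $\cD(O)$ for double cones and wedges, and
\begin{equation}\label{eq:cov}
U(g)\Pi(X)=\Pi(\Ad(g)X)U(g)\qquad(g\in\cP,\ X\in\g).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: Linearity in $\beta$.} Fix $a$ and $\psi$ as above. By monotonicity, $f(O(a,b))$ has the same limit $f_\infty$ along all timelike rays from $a$. So Proposition~\ref{prop:axis} gives $f(O(a,b))=f_\infty-\kappa(\beta)$ whenever $O_0\Subset O(a,b)$, where $\kappa$ is homogeneous of degree $1$ on $V_+$. For small $\beta$,
\begin{equation}\label{eq:kappa}
\kappa(\beta)=\mu\{y<n\cdot\beta\}.
\end{equation}
In particular, the $y$-marginal of $\mu$ is a multiple of Lebesgue measure. As $\eps\to0$, this implies
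\[ \kappa(\beta)\log\frac1\eps=\int_\eps^1\mu\{y<\lambda\,n\cdot\beta\}\frac{d\lambda}{\lambda^2}=\int_{y>\eps}\frac{n\cdot\beta}y\,d\mu+O(1). \]
So $\kappa$ is a limit of linear functions, hence linear. By polarization and the density of $\cD(O_0)$, the vector $K_{O(a,b)}\psi$ is affine in $\beta$.

\emph{Step 2: Definition of $\Pi$.} Step~1 says that $\langle\hat a,\hat b\rangle\,iK_{O(a,b)}\psi$ is a linear function of $\hat b$ that vanishes at $\hat b=\hat a$. By the same argument for past cones, it is linear in $\hat a$. The pairs $(a,b)$ with $O_0\Subset O(a,b)$ form a product of open sets, so this function extends to a bilinear map on $\R^{2,3}$. Its symmetric part vanishes on the null cone and is thus proportional to $\langle\cdot,\cdot\rangle$. Hence
\[ iK_O\psi=\Pi(h_O)\psi+\zeta\qquad(O_0\Subset O), \]
with a linear map $X\mapsto\Pi(X)\psi$ and a vector $\zeta$.

A wedge $W\Supset O_0$ is an increasing union of double cones $O_n$ with $h_{O_n}\to h_W$. So $dU(h_W)\psi=\Pi(h_W)\psi+\zeta$. These $h_W$ form an open part of a connected adjoint orbit that spans $\fp$ and is symmetric under $h\mapsto-h$. They therefore lie in no affine hyperplane of $\fp$. We conclude that $\zeta=0$ and $\Pi=dU$ on $\fp$. The elements $h_O$ of large double cones span $\g$. So $\Pi(X)$ is well defined on $\cD$, is skew-symmetric, and satisfies \eqref{eq:cov}.

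\emph{Step 3: Invariance.} Let $\psi\in\sH(O_1)\cap\cH^\infty$ and $O_1\Subset O_2$. The $h_O$ with $O_1\Subset O\subset O_2$ span $\g$, and $iK_O\psi\in\sH(O)$. Hence $\Pi(X)\psi\in\sH(O_2)$. Being closable, $\Pi(X)$ is continuous from the Fr\'echet space $\sH(O_2)\cap\cH^\infty$ to $\cH$. Now \eqref{eq:cov} shows that $\Pi(X)\psi\in\cH^\infty$. It also shows that
\[ \Theta(X,Y):=[\Pi(X),\Pi(Y)]-\Pi([X,Y]) \]
vanishes for $X\in\fp$.

\emph{Step 4: The remaining brackets.} Write $h_{O(a,b)}=d_a-k_a(\beta)$. Here $d_a$ generates the dilations with center $a$, and the $k_a(\beta)$ form the abelian algebra of special conformal generators at $a$. Fix $0<y_1<y_2<y_0$. For a bounded Borel function $\varphi$ on $\mathbb S^1$, let $m(\varphi)$ be the sesquilinear form on $\cD(O_0)$ obtained by polarizing
\[ \psi\mapsto\int_{y_1<y<y_2}\varphi(\bn)\,d\mu_\psi. \]
For an open set $J$, the set $J\times(y_1,y_2)$ is an increasing union of sets $\{y_1<y<\rho\}$, where $\rho=y_1$ outside $J$. So $m(1_J)\psi$ exists as the weak limit of the bounded sequence $(K_{y_1}-K_\rho)\psi$. Integrating over level sets, we see that $\varphi\mapsto m(\varphi)\psi$ is a bounded map $C(\mathbb S^1,\R)\to\cH$. By \eqref{eq:comm}, the bounded antisymmetric form
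\[ c(\varphi,\varphi')=\mathrm{Im}\langle m(\varphi)\psi,m(\varphi')\psi\rangle \]
vanishes on functions with disjoint supports.

Such a form is zero. Indeed, let $e_j$ be the tent functions of $4l$ equidistant nodes. Splitting the indices modulo $4$ and choosing signs, we find $\sum_j|c(e_j,e_{j+1})|\le4\|c\|$. On the piecewise linear interpolants of $\varphi$ and $\varphi'$, the form equals
\[ \sum_j(\varphi_j\varphi'_{j+1}-\varphi_{j+1}\varphi'_j)\,c(e_j,e_{j+1}), \]
which tends to $0$ as $l\to\infty$.

Differentiating $\int_{y_1}^{y_2}\kappa(ye_0+\eps\beta)\,dy$ at $\eps=0$ with the help of \eqref{eq:kappa}, we get
\[ i\,m(n\cdot\beta)=(y_2-y_1)\,\Pi(k_a(\beta)). \]
So $c=0$ and polarization yield $\Theta(k_a(\beta),k_a(\beta'))=0$ on $\cD(O_0)$, for all $a$ in an open set. Modulo $\fp$, the difference $k_a(\beta)-k_0(\beta)$ is a fixed non-zero multiple of $(a\cdot\beta)d_0$. Comparing the terms that are constant and linear in $a$, we obtain $\Theta(k_0(\beta),k_0(\beta'))=0$ and $\Theta(d_0,k_0(\beta))=0$. Hence $\Theta=0$.
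\end{proof}

\subsection{Integration}

Local vectors are analytic for the modular groups on one side of the real axis only. The next lemma shows that this suffices.

\begin{lem}\label{lem:qa}
Let $O_0$ be a double cone contained in the double cone or wedge $O$. Then $\cD(O_0)$ is a core for $K_O$. For $\psi\in\cD(O_0)$, $\eta\in\cD$ and $X\in\g$,
\begin{equation}\label{eq:inter}
\langle\eta,V_O(t)\Pi(X)\psi\rangle=-\langle\Pi(e^{t\ad h_O}X)\eta,V_O(t)\psi\rangle.
\end{equation}
\end{lem}

\begin{proof}
Consider the span of the vectors $U(\varphi)\psi_0\in\cD(O_0)$, where $\psi_0\in\cD(O_0)$ and $\varphi$ is a test function of Gevrey class $3/2$ on $\cP$, supported sufficiently close to the identity. By \eqref{eq:cov}, this space is $\Pi$-invariant, and it is dense in $\cD(O_0)$ for the graph norm of each $\Pi(X)$. Its elements satisfy $\|K_W^k\psi\|\le C^{k+1}k!^{3/2}$. By \eqref{eq:tail} and $\psi\in\mathrm{dom}(e^{-\pi K_O})$, they also satisfy
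\[ \|K_O^kV_O(t)\psi\|\le C^{k+1}k!^{3/2}\qquad(0\le\mathrm{Im}\,t\le1). \]
Suppose that a holomorphic function $\phi$ on the upper unit half-disc obeys such derivative bounds and vanishes to infinite order at $0$. Taylor's formula gives $|\phi(t)|\le Ce^{-c/|t|^2}$. So $\log|\phi|$ is not integrable on the boundary, and $\phi=0$.

If $\eta\perp(K_O\pm i)\cD(O_0)$, this applies to $\phi(t)=\langle\eta,V_O(t)\psi\rangle-e^{\pm t}\langle\eta,\psi\rangle$. As the first term is bounded on $\R$, we get $\eta=0$. This proves the core property. For \eqref{eq:inter}, we may assume that $[h_O,X]=jX$ with $j\in\{-1,0,1\}$. By Proposition~\ref{prop:lie}, the argument then applies to
\[ \phi(t)=\langle\eta,V_O(t)\Pi(X)\psi\rangle+e^{jt}\langle\Pi(X)\eta,V_O(t)\psi\rangle.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $O_1\Subset O$ be double cones, and put $O_t=\exp(th_O)O_1$. We take $X=h_{O_1}$, $\psi\in\cD(O_1)$ and $\eta\in\cD(O_t)$ in \eqref{eq:inter}. By the core property,
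\[ V_O(t)K_{O_1}V_O(t)^*=K_{O_t}. \]
So the standard subspaces $V_O(t)\sH(O_1)$ and $\sH(O_t)$ have the same modular operator. Their Tomita operators are restrictions of that of $\sH(O)$ to the same domain, hence the subspaces coincide. By (H4),
\begin{equation}\label{eq:modcov}
V_O(t)\cA(O_1)V_O(t)^*=\cA(\exp(th_O)O_1).
\end{equation}
The $\cP$-invariant space $\cD$ is a core for the generators of $\cP$. Repeated use of \eqref{eq:inter} thus shows that $V_O(t)\cD(O_1)\subset\cH^\infty$. Therefore $V_O(t)\cD(O_1)\subset\cD(O_t)$, and $V_O(t)\Pi(X)=\Pi(e^{t\ad h_O}X)V_O(t)$ on $\cD(O_1)$.

Now fix $O_0$. Choose double cones $O^1,\dots,O^{10}\Supset O_0$ whose Euler elements $h_1,\dots,h_{10}$ form a basis of $\g$. Near the identity of $G$ we define
\[ \tilde U\big(\exp(t_1h_1)\cdots\exp(t_{10}h_{10})\big)=V_{O^1}(t_1)\cdots V_{O^{10}}(t_{10}). \]
For a smooth path $g_s$ near the identity and $\psi\in\cD(O_0)$, the preceding relations give
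\[ \frac d{ds}\tilde U(g_s)\psi=\Pi(\dot g_sg_s^{-1})\tilde U(g_s)\psi. \]
Hence $\langle\tilde U(g_s)\eta,\tilde U(g_sg')\psi\rangle$ is constant in $s$ for $\eta,\psi\in\cD(O_0)$ and small $g'$. So $\tilde U$ is a local homomorphism. It extends to a unitary representation of the simply connected group $G$, which fixes $\Omega$.

The generators of $\tilde U$ agree with $\Pi$ on $\cD(O_0)$. By Lemma~\ref{lem:qa}, $\tilde U(\exp th_O)=V_O(t)$ for all double cones and wedges containing $O_0$. It follows that $\tilde U$ does not depend on $O_0$, so this identity holds for all double cones and wedges. By (A4), $\tilde U$ extends $U|_\cP$. Its positive cone is invariant and contains the time translations, so $\tilde U$ has positive energy.

By \eqref{eq:modcov}, (a) holds for $g$ near the identity, locally uniformly in $O$. Subdividing the path gives (a) in general. Finally, a light cone is the image of a double cone under a special conformal transformation, and (a) applies to all double cones compactly contained in the latter. By (A1), assertion (b) carries over to light cones.
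\end{proof}

\section{Outlook}\label{sec:5}

The first remaining problem is to establish (Ent), beginning with the free massless scalar field. One would also like to derive it from a local stress tensor, or to replace differentiability by finiteness alone. Only the brick decompositions of the ribbons \eqref{eq:ribbon} and of their small perturbations are needed for Theorem~\ref{thm:main}.

Condition (A5) includes duality for annuli. In the presence of superselection sectors it should therefore be imposed on a field net. For fermionic fields this calls for a graded version of Section~\ref{sec:2}.

In dimension $1+3$ the cuts are spheres, which have no arbitrarily fine homogeneous cell decompositions of bounded shape. So Proposition~\ref{prop:alpha}(c) has no direct analog, in accordance with the logarithmic term in the entropy of a ball. Isolating this term might lead to a global version of \cite{OAI26} that uses no pointlike fields.

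\appendix
\section{Standard subspaces}

We refer to \cite{Lo08} for standard subspaces and their modular operators. Put $K_\sH=-\frac1{2\pi}\log\Delta_\sH$.
\begin{itemize}
\item[(H1)] If $\sH_1\subset\sH_2$ are standard, then the Tomita operator of $\sH_2$ extends that of $\sH_1$. Hence $(1+s\Delta_{\sH_1})^{-1}\le(1+s\Delta_{\sH_2})^{-1}$ for $s>0$.
\item[(H2)] The sum of the real orthogonal projections onto $\sH$ and $i\sH$ is $2(1+\Delta_\sH)^{-1}$ (\cite{RvD77}). So if the projections onto $\sH_n$ converge strongly to the projection onto a standard subspace $\sH$, then $\Delta_{\sH_n}^{it}\to\Delta_\sH^{it}$ strongly. Here $\sH_n$ need only be standard in its closed complex span, and $\Delta_{\sH_n}^{it}$ is extended by $0$.
\item[(H3)] (Wiesbrock's Theorem, \cite[Thm.~3.21]{Lo08}) Let $\sH_1\subset\sH_0$ be standard, and put $\sH_\lambda=\lambda^{iK_{\sH_0}}\sH_1$ for $\lambda>0$. Suppose that $\sH_\lambda\subset\sH_1$ for $\lambda\ge1$. Then $\sH_\lambda=e^{i\lambda P}\sH_0$, where $P\ge0$ and $K_{\sH_0}$ generate a representation of the affine group of $\R$. On its smooth vectors, $K_{\sH_\lambda}=K_{\sH_0}-\lambda P$. Testing against these vectors shows that $K_{\sH_\lambda}\psi$ is affine in $\lambda$ on any interval where it is defined.
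\item[(H4)] (\cite[Prop.~3.24]{Lo08}) Let $\Omega$ be cyclic and separating for $\cM$. Von Neumann subalgebras $\cN_1,\cN_2\subset\cM$ with $\overline{(\cN_1)_{\rm sa}\Omega}=\overline{(\cN_2)_{\rm sa}\Omega}$ coincide.
\end{itemize}

\end{document}
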